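\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{Remark}{Remark}

\def\E{\mathbf{E}}
\def\Pr{\mathbf{Pr}}
\def\Var{\mathbf{Var}}
\def\Cov{\mathbf{Cov}}
\def\cE{\mathcal{E}}
\def\Reff{R_{\mathrm{eff}}}
\def\e{\varepsilon}
\def\s{\sigma}
\def\om{\omega}
\def\g{\gamma}
\def\ttau{\tilde{\tau}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\newcommand{\brac}[1]{\left(#1\right)}

\title{On the cover time and the maximum of the Gaussian free field: an exact formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G=(V,E)$ be a connected graph with cover time $C_G$ and maximum hitting time $H$. Let $\eta$ be its zero-average Gaussian free field and let $M=\E\max\eta$. We prove an exact formula for the expected time to cover $G$ in terms of the running maxima of $\eta$, read in the reverse of the order in which the walk finds the vertices. It implies that
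$$|E|M^2\le C_G\le |E|M^2+\tfrac12H\log(C_G/H)+6H,$$
and the constant $\frac12$ is best possible. The previous error term, due to Ding, Lee and Peres and to Zhai, was $O(\sqrt{HC_G})$. We also couple the random cover time with $|E|(\max\eta)^2$ to the same accuracy in $L^1$. So on every graph these two variables have the same fluctuations at all larger scales.
\end{abstract}

\section{Introduction}
Consider a simple random walk on a connected graph $G=(V,E)$ with $n\ge2$ vertices, and let $\tau$ be the number of steps it makes until no vertex is left unvisited. The {\em cover time} of $G$ is $C_G=\max_v\E_v\tau$, where the subscript gives the starting vertex. Write $H(x,y)$ for the expected time to reach $y$ from $x$, and put
$$H=\max_{x,y}H(x,y),\qquad H_0=\min_{x\ne y}H(x,y).$$
Let $\eta=(\eta_x,x\in V)$ be the Gaussian Free Field (GFF) of $G$, normalized to have average zero under the stationary distribution $\pi$ (see Section \ref{gff}). Put
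$$\eta^*=\max_{x\in V}\eta_x,\qquad M=\E\eta^*.$$
The next theorem collects the main general estimates for the cover time in terms of these parameters.
\begin{theorem}\label{known}
The following hold for all connected graphs.
\begin{description}
\item[\cite{Mat}] $H_0\log n\le C_G\le H(1+\log n)$.
\item[\cite{Ald}] If $H=o(C_G)$ then $\tau/C_G\to1$ in probability.
\item[\cite{DLP}] $C_G=\Theta(|E|M^2)$.
\item[\cite{DLP,Z}] $C_G=|E|M^2+O(\sqrt{HC_G})$, and $\tau$ is concentrated in a window of width $O(\sqrt{HC_G})$.
\end{description}
\end{theorem}
In the last item the upper bound is due to Ding, Lee and Peres. The lower bound is due to Zhai, following work of Ding \cite{Ding} on trees and graphs of bounded degree. It turns first order questions about cover times into Gaussian computations. This is how Frieze, Pegden and Tkocz \cite{FPT} showed that the giant component of $G_{n,(1+\e)/n}$ has cover time $(1+o(1))n\log^2N$ with high probability, when $\e\to0$ and $N=\e^3n\to\infty$.

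Beyond the first order, the relation between the walk and the field has been studied one family of graphs at a time. Ding and Zeitouni \cite{DZ} found that on the binary tree $C_G$ and $|E|M^2$ have different second order terms. For planar lattices see Ding \cite{Ding2} and the recent limit laws of Louidor and Saglietti \cite{LS} and Zhou \cite{Zhou}. In these examples the discrepancy and the fluctuations are both much smaller than $\sqrt{HC_G}$. So one would like to know, for a general graph, what the difference $C_G-|E|M^2$ is and how much of the distribution of $\tau$ can be read from the field.

Our starting point is an identity. Let $x_1,x_2,\ldots,x_n$ be the vertices in the order of their first visits. Take $\eta$ independent of the walk and define
\begin{equation}\label{defD}
S_i=\max_{j\ge i}\eta_{x_j},\qquad S_{n+1}=0,\qquad D=\sum_{i=1}^n(S_i-S_{i+1})^2 .
\end{equation}
\begin{theorem}\label{exact}
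For every connected graph,
\begin{equation}\label{exactpi}
\E_\pi\tau=|E|\cdot\E_\pi\brac{(\eta^*)^2+D}.
\end{equation}
More generally, $\E_v\tau=|E|\cdot\E_v\brac{(\eta^*)^2-2\eta_v\eta^*+D}$ for every $v\in V$.
\end{theorem}
The walk enters the right hand side only through an ordering of $V$. We can estimate $\E D$ uniformly over all orderings, and this gives the optimal error term.
\begin{theorem}\label{mean}
For every connected graph,
\begin{equation}\label{mean1}
0\le C_G-|E|M^2\le\frac H2\log\frac{C_G}{H}+6H .
\end{equation}
Furthermore,
\begin{equation}\label{mean2}
C_G-|E|M^2\ge\frac{H_0}2\log\frac{C_G}{H}-O(H).
\end{equation}
\end{theorem}
The relative error in $C_G\approx|E|M^2$ thus drops from $\sqrt{H/C_G}$ to $(H/C_G)\log(C_G/H)$, and the additive error never exceeds $\frac12H\log\log n+O(H)$. On the complete graph $H_0=H$, so the constant $\frac12$ cannot be improved. By \eqref{mean2} the discrepancy has order $H\log\log n$ for large $n$ whenever $H=O(H_0)$, for example on tori of dimension at least three. On the emerging giant, the estimates in \cite{FPT} give $H=O(n\log N)$. The error in passing from the walk to the field is then $O(n\log N\log\log N)$ in place of $O(n\log^{3/2}N)$.

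The whole distribution of $\tau$ is determined to the same accuracy.
\begin{theorem}\label{law}
For every connected graph and every starting vertex, $\tau$ and $\eta$ can be coupled so that
$$\E\left|\tau-|E|(\eta^*)^2\right|\le\frac H2\log\frac{C_G}{H}+8H .$$
\end{theorem}
If time is measured by the local time at one vertex, then there is a coupling with an almost sure bound. Give the walk independent exponential holding times of mean one, and let $\ttau$ be the time at which this continuous time walk covers $G$. Let $L_x(t)$ be the time spent at $x$ up to time $t$, divided by the degree of $x$. Put $\Lambda(z)=-\log\Pr(\xi>z)$, where $\xi$ is a standard normal, and write $\Reff$ for effective resistance.
\begin{theorem}\label{local}
Start the walk at $o\in V$. Let $\rho^2=\max_x\Reff(o,x)$ and $Y=\max_{x\ne o}(\eta_x-\eta_o)$. There is a coupling in which, almost surely,
\begin{equation}\label{sandwich}
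\tfrac12Y_+^2\ \le\ L_o(\ttau)\ \le\ \rho^2\Lambda(Y/\rho)\ \le\ \tfrac12Y_+^2+\rho^2\log(1+Y_+/\rho)+\rho^2 .
\end{equation}
\end{theorem}
The first inequality in \eqref{sandwich} is known. It follows from a stochastic domination that was asked for by Ding \cite{Ding} and proved by Lupu \cite{Lupu} and Zhai \cite{Z}. The second inequality is new, and it is an equality when $G$ is a star with center $o$.

By Theorem \ref{law}, a limit law for $|E|(\eta^*)^2$ on any scale much larger than $H\log(2C_G/H)$ is also a limit law for $\tau$, and conversely. In particular we can say what happens inside the window of Theorem \ref{known}. Here and below,
$$\s^2=\frac{H}{2|E|}.$$
\begin{corollary}\label{window}
If $H=o(C_G)$ then, in the coupling of Theorem \ref{law},
$$\frac{\tau-C_G}{\sqrt{2HC_G}}-\frac{\eta^*-M}{\s}\to0\quad\text{in }L^1.$$
\end{corollary}
We give one concrete application. Berestycki, Hermon and Teyssier \cite{BHT} determined which vertex-transitive graphs of bounded degree have the standard Gumbel fluctuations. The following graphs lie outside that class.
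\begin{corollary}\label{airy}
Fix $d$, and let $F_k$ be vertex-transitive $d$-regular expanders on $k$ vertices, with $k\to\infty$ along a sequence. Let $G$ be the Cartesian product of $F_k$ and a cycle of length $k$, so that $n=k^2$. Then $H=O(n)$, and there are numbers $g=g(k)=\Theta(1)$ such that
$$\frac{\tau-2g|E|\log n}{|E|\sqrt{8g\log n}}$$
converges in distribution to the area under a standard Brownian excursion.
\end{corollary}
The final section of \cite{DLP} asks whether the standard deviation of $\tau$ is always $O(H)$. Corollary \ref{airy} shows that it need not be, even for vertex-transitive graphs of bounded degree. (Cruder counterexamples may well have been noticed before.)

The proofs in \cite{DLP,Ding,Z} rest on the generalized second Ray--Knight theorem \cite{EKMRS}. We use no isomorphism theorem and no majorizing measures. Instead we follow the maximum of the field over the set of {\em unvisited} vertices. Suitable Gaussian expectations involving this maximum are martingales as long as the walk finds no new vertex, and their jumps at the times of discovery are explicit. The use of Gaussian integration by parts to relate a field to a walk goes back to Brydges, Fr\"ohlich and Spencer \cite{BFS}. Sabot and Tarr\`es \cite{ST} gave a martingale proof of the Ray--Knight theorem, and Bauerschmidt, Helmuth and Swan \cite{BHS} derived isomorphism theorems from symmetries of the field. The integration by parts in Lemma \ref{domination} is of the kind used in these papers.

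Section \ref{tools} contains the standard facts that we need. Theorems \ref{exact}--\ref{local} are proved in Sections \ref{pexact}--\ref{plocal}, and the corollaries in Section \ref{pcor}.

\section{Tools}\label{tools}
\subsection{Gaussian Free Field}\label{gff}
We allow symmetric edge weights $c_{xy}\ge0$, including loops, so Theorems \ref{exact}--\ref{local} hold for every finite irreducible reversible Markov chain. The degree of $x$ is $d_x=\sum_yc_{xy}$, and $|E|$ stands for $\frac12\sum_xd_x$. The walk $(X_t)$ has transition matrix $P(x,y)=c_{xy}/d_x$, and $\pi_x=d_x/2|E|$. For $f\in\mathbb{R}^V$ let
$$\Delta f(x)=\sum_yc_{xy}(f_y-f_x)=d_x(Pf-f)(x),\qquad \cE(f)=\frac12\sum_{x,y}c_{xy}(f_x-f_y)^2 .$$

\noindent\textbf{Definition 1.} The GFF $\eta$ is the Gaussian vector with density proportional to $e^{-\cE(f)/2}$ on the hyperplane $\sum_x\pi_xf_x=0$. We write $Z_{xy}=\E(\eta_x\eta_y)$.

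\medskip
We have $\eta^*\ge0$ and $\E(\eta_x-\eta_y)^2=\Reff(x,y)$, so the coordinates of $\eta$ are almost surely distinct. The field $\eta-\eta_o$ is the GFF pinned at $o$ that is used in \cite{DLP,FPT,Z}. Its expected maximum is also $M$. Its covariance is the Green function of the walk killed at $o$, which is nonnegative.

The covariance $Z$ inverts the form $\cE$ on the hyperplane. That is, for every $f\in\mathbb{R}^V$ we have $-\sum_xf_x\,\Delta Z_{\cdot y}(x)=f_y-\sum_x\pi_xf_x$, or equivalently
\begin{equation}\label{lap}
\Delta Z_{\cdot y}(x)=\pi_x-1_{x=y}.
\end{equation}
It follows that
\begin{equation}\label{hit}
H(x,y)=2|E|(Z_{yy}-Z_{xy}),
\end{equation}
since both sides vanish at $x=y$ and solve $Pf-f=-1$ elsewhere. Averaging \eqref{hit} over $x$ gives $Z_{yy}\le\s^2$. Hence, with $\alpha=H_0/H$,
\begin{equation}\label{covbounds}
|Z_{xy}|\le\s^2\text{ for all }x,y,\qquad \alpha\s^2\le Z_{xx}-Z_{xy}\le\s^2\text{ for }x\ne y.
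\end{equation}

\subsection{Normal Properties}
If $f$ is locally Lipschitz, and $f$ and its gradient have polynomial growth, then Gaussian integration by parts gives
\begin{equation}\label{ibp}
\E(\eta_xf(\eta))=\sum_yZ_{xy}\,\E(\partial_yf(\eta)).
\end{equation}
We only use this for functions that are differentiable wherever the coordinates are distinct. The variance of the maximum of a Gaussian vector is at most the largest variance of a coordinate, so
\begin{equation}\label{var}
\Var(\eta^*)\le\s^2 .
\end{equation}
Both facts can be found in Chatterjee \cite{Chat}. If $(A,\phi)$ is a centered Gaussian vector, where $A$ is a scalar, and $f$ is bounded, then
\begin{equation}\label{tilt}
\E\brac{e^{tA-t^2\Var(A)/2}f(\phi)}=\E f\brac{\phi+t\,\Cov(A,\phi)}.
\end{equation}

Next let $\kappa(z)=\E(\xi\mid\xi>z)=\Lambda'(z)$. Then $\kappa(z)>z_+$ and
$$\kappa'(z)=\kappa(z)(\kappa(z)-z)=1-\Var(\xi\mid\xi>z)\in(0,1).$$
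Thus $\kappa(z)-z\kappa'(z)>0$ for all $z$, which says that $r\kappa(a/r)$ increases with $r>0$. Therefore
\begin{equation}\label{smallvar}
\E(r\xi\mid r\xi>a)\le\kappa(a)\qquad\text{for }0<r\le1,\ a\in\mathbb{R}.
\end{equation}
Also $\Lambda(z)=z^2/2+\log(\sqrt{2\pi}\kappa(z))$. Since $\kappa(z)\le1+z$ for $z\ge0$ and $\Lambda(z)\le\log2$ for $z\le0$, we get
\begin{equation}\label{Lambda}
\Lambda(z)\le\tfrac12z_+^2+\log(1+z_+)+1 .
\end{equation}

\subsection{Couplings}
For real random variables write $A\preceq B$ if $\Pr(A>t)\le\Pr(B>t)$ for all $t$. For integrable $A,B$ let
$$d_W(A,B)=\int_{\mathbb{R}}|\Pr(A>t)-\Pr(B>t)|\,dt .$$
This is the minimum of $\E|A-B|$ over all couplings. It is attained by the {\em quantile coupling}, in which all variables are nondecreasing functions of one uniform variable. If $A\preceq B$, then $A\le B$ in the quantile coupling and $d_W(A,B)=\E B-\E A$.

\section{Proof of Theorem \ref{exact}}\label{pexact}
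For a nonempty set $U\subseteq V$ let $\eta_U^*=\max_{y\in U}\eta_y$, and let $T_U$ be the first time that the walk is in $U$. Define
$$W(U,x)=\E\brac{(\eta^*_U-\eta_x)^2-\eta_x^2}=\E\brac{(\eta_U^*)^2}-2\E(\eta_x\eta^*_U).$$
\begin{lemma}\label{onestep}
For every $x\in V$ we have $\E_xT_U=|E|\cdot\big(W(U,x)-\E_xW(U,X_{T_U})\big)$.
\end{lemma}
\begin{proof}
Let $\mu_U(y)$ be the probability that the maximum of $\eta$ over $U$ is attained at $y$. By \eqref{ibp},
\begin{equation}\label{mu}
\E(\eta_x\eta_U^*)=\sum_{y\in U}\mu_U(y)Z_{xy}.
\end{equation}
By \eqref{lap}, the Laplacian of the right hand side equals $\pi_x$ at every $x\notin U$. So at such a vertex the function $w=W(U,\cdot)$ satisfies $(Pw-w)(x)=-2\pi_x/d_x=-1/|E|$. Hence $|E|w(X_t)+t$ is a martingale up to time $T_U$, and the lemma follows by optional stopping.
\end{proof}

Now start the walk at $x_1=v$. Let $t_i$ be the time of the first visit to $x_i$, and let $U_i=\{x_i,\ldots,x_n\}$. At time $t_i$ the set of unvisited vertices is $U_{i+1}$, and $t_{i+1}$ is the time at which this set is hit. The strong Markov property and Lemma \ref{onestep} give
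$$\E_v(t_{i+1}-t_i)=|E|\cdot\E_v\big(W(U_{i+1},x_i)-W(U_{i+1},x_{i+1})\big).$$
We sum over $i$. Because $\eta$ is independent of the walk, the result is
\begin{equation}\label{summed}
\frac{\E_v\tau}{|E|}=\E_v\brac{\eta_{x_n}^2-\eta_v^2+\sum_{i=1}^{n-1}\Big((S_{i+1}-\eta_{x_i})^2-(S_{i+1}-\eta_{x_{i+1}})^2\Big)}.
\end{equation}
For $i<n$ the maximum $S_i$ equals either $\eta_{x_i}$ or $S_{i+1}$. In both cases
$$(S_{i+1}-\eta_{x_i})^2=(S_i-\eta_{x_i})^2+(S_i-S_{i+1})^2 .$$
After this substitution the sum in \eqref{summed} telescopes. Since $S_1=\eta^*$ and $S_n=\eta_{x_n}$, the expression inside the expectation becomes $(\eta^*-\eta_v)^2-\eta_v^2+D$. This proves the formula for $\E_v\tau$. Averaging over $v$ gives \eqref{exactpi}, because $\sum_v\pi_v\eta_v=0$. \qed

\section{Proof of Theorem \ref{mean}}\label{pmean}
What remains is a statement about the field alone. We write $\log^+z=\log\max\{z,1\}$.
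\begin{lemma}\label{gaps}
Let $x_1,\ldots,x_n$ be any fixed ordering of $V$, and define $D$ by \eqref{defD}. Then
$$2\alpha\log^+(M/\s)-O(1)\le\frac{\E D}{\s^2}\le2\log(1+M/\s)+6,$$
where the implied constant is absolute.
\end{lemma}
\begin{proof}[Proof of Theorem \ref{mean}]
By \eqref{exactpi} we have $C_G\ge\E_\pi\tau\ge|E|\,\E((\eta^*)^2)\ge|E|M^2$. In particular $M^2/\s^2\le2C_G/H$. As $C_G\ge H$, this gives
\begin{equation}\label{logs}
\log(1+M/\s)\le\tfrac12\log(C_G/H)+1 .
\end{equation}
By \eqref{mu} and \eqref{covbounds} we have $|\E(\eta_v\eta^*)|\le\s^2$. We apply Lemma \ref{gaps} conditionally on the walk. Then Theorem \ref{exact} and \eqref{var} give
\begin{equation}\label{upperM}
C_G\le|E|\brac{M^2+2\s^2\log(1+M/\s)+9\s^2}.
\end{equation}
Since $|E|\s^2=H/2$, we obtain \eqref{mean1} from \eqref{logs} and \eqref{upperM}.

It also follows from \eqref{upperM} that $C_G/H\le6\max\{1,M^2/\s^2\}$, and so $\log^+(M/\s)\ge\frac12\log(C_G/H)-1$. Now \eqref{mean2} follows from \eqref{exactpi} and the lower bound in Lemma \ref{gaps}.
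\end{proof}
\begin{Remark}
Let $R=\max_{x,y}\Reff(x,y)$. Then $\s^2\le R$ by \eqref{hit}, and $M\ge\sqrt{R/2\pi}$ by considering the maximum over two vertices. So \eqref{upperM} yields $|E|M^2\le C_G\le63|E|M^2$, which is the third item of Theorem \ref{known} with explicit constants.
\end{Remark}

We now prove Lemma \ref{gaps}. After rescaling $\eta$ we may assume that $\s=1$. The intervals $[S_{i+1},S_i)$, $1\le i<n$, partition $[S_n,S_1)$. For $s\in[S_{i+1},S_i)$ let
$$\om=\om(s)=S_i-s=\eta_{x_i}-s .$$
This is the amount by which the running maximum overshoots the level $s$. For a function $f$ of $s$ and $\om$ we use the notation
$$\av{f}=\E\int_{S_n}^{S_1}f(s,\om(s))\,ds .$$
All such expectations below are finite, since $0\le\om\le S_1-S_n$. We have
\begin{equation}\label{Dom}
\E D=2\av{\om}+\E(S_n^2),
\end{equation}
and $S_n$ is a centered normal of variance at most one. The next lemma expresses the fact that the overshoot at a high level $s$ is of order at most $1/s$.
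\begin{lemma}\label{overshoot}
Let $g\ge0$ be a bounded Lipschitz function of $s$, and let $j\in\{1,2\}$. Then
$$\alpha j\av{\om^{j-1}g}-\av{\om^j|g'|}\ \le\ \av{(s+\om)\om^jg}\ \le\ j\av{\om^{j-1}g}+\av{\om^j|g'|}.$$
\end{lemma}
\begin{proof}
Let $F(y,z)=\int_z^y(y-s)^jg(s)\,ds$ if $y>z$, and let $F(y,z)=0$ otherwise. This function is continuously differentiable. For $y>z$ its partial derivatives satisfy
$$F_1=j\int_z^y(y-s)^{j-1}g(s)\,ds\ge0,\qquad F_1+F_2=\int_z^y(y-s)^jg'(s)\,ds .$$
Fix $i<n$ and put $x=x_i$. Let $J\in\{x_{i+1},\ldots,x_n\}$ be the vertex at which $S_{i+1}$ is attained. Evaluating $F$ and its derivatives at $(\eta_x,S_{i+1})$, we get from \eqref{ibp} that
$$\E(\eta_xF)=\E(Z_{xx}F_1+Z_{xJ}F_2)=\E\big((Z_{xx}-Z_{xJ})F_1+Z_{xJ}(F_1+F_2)\big).$$
By \eqref{covbounds} we have $\alpha\le Z_{xx}-Z_{xJ}\le1$ and $|Z_{xJ}|\le1$. On the range of integration, $\eta_x=s+\om(s)$. Summing over $i$ proves the lemma.
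\end{proof}
In the rest of this section, $\g=\g(s)=1/\max\{s,1\}$.

\subsection{Lower Bound}
We first show that
\begin{equation}\label{second}
\av{\om^2\g}=O(1).
\end{equation}
The upper bound of Lemma \ref{overshoot}, with $j=2$ and $g=\g^2$, says that $\av{f}\le0$ for
$$f=(s+\om)\om^2\g^2-2\om\g^2-\om^2|(\g^2)'| .$$
For $s>1$ we have $f-\om^2\g=s^{-2}(\om^3-2\om-2\om^2/s)\ge-O(s^{-2})$. For $s<1$ we have $f-\om^2\g=\om^3-(1-s)\om^2-2\om\ge-O((2-s)^3)$. These two error terms integrate to $O(1+S_n^4)$ over $[S_n,S_1]$, and \eqref{second} follows.

Now use the lower bound of Lemma \ref{overshoot} with $j=1$ and $g=\g$. We have $s\g\le1$, $\om|\g'|\le|\g'|+\om^2\g$ and $\int|\g'|=1$. Therefore
$$\av{\om}\ge\av{s\om\g}\ge\alpha\av{\g}-\av{\om^2\g}-\av{\om|\g'|}\ge\alpha\av{\g}-O(1).$$
Finally $\log^+$ is 1-Lipschitz, so \eqref{var} gives
$$\av{\g}\ge\E\log^+S_1-\E\log^+S_n\ge\log^+M-2 .$$
In view of \eqref{Dom}, this proves the lower bound in Lemma \ref{gaps}.

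\subsection{Upper Bound}
Put $b=1-s\g+|\g'|$. Completing the square, we see that
$$(s+\om)\om\g-\om|\g'|=\om+\g\om^2-b\om\ge\om-\frac{b^2}{4\g}.$$
So the upper bound of Lemma \ref{overshoot}, with $j=1$ and $g=\g$, gives $\av{\om}\le\av{\g+b^2/4\g}$. The function $\g+b^2/4\g$ equals $1/s+1/(4s^3)$ for $s>1$, and it equals $1+(1-s)^2/4$ for $s<1$. Hence
$$\av{\om}\le\E\brac{\log^+S_1+\frac18+(1-S_n)_++\frac{(1-S_n)_+^3}{12}}.$$
Since $S_1\ge0$, Jensen's inequality gives $\E\log^+S_1\le\log(1+M)$. Also $\E(1-S_n)^2\le2$ and $\E(1-S_n)^4\le10$. The last three terms therefore contribute at most $\frac18+\sqrt2+10^{3/4}/12<\frac52$. By \eqref{Dom} we get $\E D\le2\log(1+M)+6$, and Lemma \ref{gaps} is proved. \qed

\section{Proof of Theorem \ref{law}}\label{plaw}
We already know that the two variables have nearly the same mean. It is therefore enough to show that one of them nearly dominates the other. Let $Q(f)=\frac12\sum_xd_xf_x^2$. By \eqref{covbounds},
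\begin{equation}\label{EQ}
\E Q(\eta)\le|E|\s^2=H/2 .
\end{equation}
\begin{lemma}\label{domination}
Start the continuous time walk from $\pi$, independently of $\eta$. Then
$$|E|(\eta^*)^2+Q(\eta)\ \preceq\ \ttau+Q(\eta).$$
\end{lemma}
\begin{proof}
Let $\nu$ be the measure on $\mathbb{R}^V$ obtained by setting $f_x=a-\eta_x$, where $\eta$ is the GFF and $a$ is integrated against Lebesgue measure on $\mathbb{R}$. The density of $\nu$ is a constant multiple of $e^{-\cE(f)/2}$. In these coordinates
\begin{equation}\label{coords}
\sum_x\pi_xf_x=a,\qquad Q(f)=|E|a^2+Q(\eta).
\end{equation}
Let $F\ge0$ be a smooth function on $\mathbb{R}$ with compact support, and put $\bar F(t)=\int_t^\infty F$. For $U\subseteq V$, $x\in V$ and $t\ge0$ define
$$\Phi(U,x,t)=\int f_x\,1_{\{f>0\text{ on }U\}}\,F(t+Q(f))\,d\nu(f).$$
The integrand has compact support in $f$, uniformly in $t\ge0$.

Suppose that $x\notin U$. Then the indicator does not involve $f_x$, and we can integrate by parts in this coordinate. We have $\partial_xe^{-\cE(f)/2}=\Delta f(x)e^{-\cE(f)/2}$ and $\partial_xQ(f)=d_xf_x$. So
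$$\Delta\Phi(U,\cdot,t)(x)=\int\Delta f(x)\,1_{\{f>0\text{ on }U\}}F(t+Q(f))\,d\nu(f)=-d_x\,\partial_t\Phi(U,x,t).$$
Hence $\Phi(U,X_t,t)$ is a bounded martingale up to time $T_U$.

If instead $x\in U$, then $\Phi(U\setminus\{x\},x,t)\le\Phi(U,x,t)$, because removing $x$ from $U$ adds a region of integration on which $f_x\le0$.

Let $U_i$ and $t_i$ be as in Section \ref{pexact}, now in continuous time. The last two observations show that $\E\Phi(U_i,x_i,t_i)$ is nonincreasing in $i$. Therefore
\begin{equation}\label{ends}
\E_\pi\Phi(\{x_n\},x_n,\ttau)\le\sum_v\pi_v\Phi(V,v,0).
\end{equation}
By \eqref{coords}, the right hand side is
$$\E\int_{\eta^*}^\infty aF\big(|E|a^2+Q(\eta)\big)\,da=\frac{\E\bar F\big(|E|(\eta^*)^2+Q(\eta)\big)}{2|E|}.$$
For the left hand side we use the symmetry $\eta\to-\eta$, which preserves $Q$, and the inequality $(a-\eta_x)_++(a+\eta_x)_+\ge2a_+$. For all $x$ and $t$ these give
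$$\Phi(\{x\},x,t)=\E\int_{\mathbb{R}}(a-\eta_x)_+F\big(t+|E|a^2+Q(\eta)\big)\,da\ge\frac{\E\bar F(t+Q(\eta))}{2|E|}.$$
So \eqref{ends} implies that $\E_\pi\bar F(\ttau+Q(\eta))\le\E\bar F(|E|(\eta^*)^2+Q(\eta))$. Letting $\bar F$ tend to the indicator of a half-line $(-\infty,t]$ proves the lemma.
\end{proof}

We now mark the starting distribution of the walk by a subscript on $\tau$ and $\ttau$. Note that $\E\ttau_\pi=\E\tau_\pi$. By Lemma \ref{domination} and \eqref{exactpi}, the distance $d_W$ between the two sides of Lemma \ref{domination} is exactly $|E|\,\E_\pi D$. By Lemma \ref{gaps} and \eqref{logs}, this is at most $\frac H2\log(C_G/H)+4H$. Removing $Q(\eta)$ from both sides costs at most $H$, by \eqref{EQ}. Thus
\begin{equation}\label{d1}
d_W\big(\ttau_\pi,|E|(\eta^*)^2\big)\le\frac H2\log\frac{C_G}H+5H .
\end{equation}

Next we pass to discrete time. Some vertex has expected return time $1/\pi_x\ge n$, so $H\ge n-1$ and $C_G\le(n-1)H\le H^2$. Given $\tau_\pi$, the variable $\ttau_\pi$ is a sum of $\tau_\pi$ independent exponentials of mean one. So $\E(\ttau_\pi-\tau_\pi)^2=\E\tau_\pi\le H^2$, and
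\begin{equation}\label{d2}
d_W(\tau_\pi,\ttau_\pi)\le H .
\end{equation}

Finally we change the starting point. A walk from $v$ has covered $G$ once it has reached $u$ and then covered $G$ afresh. So $\tau_v\preceq T+\tau_u$ for some $T\ge0$ with $\E T\le H$. This implies that $\int(\Pr(\tau_v>t)-\Pr(\tau_u>t))_+\,dt\le H$. Exchanging $u$ and $v$ gives $d_W(\tau_v,\tau_u)\le2H$, and averaging over $u$ gives $d_W(\tau_v,\tau_\pi)\le2H$. Together with \eqref{d1} and \eqref{d2}, this proves the theorem. \qed

\section{Proof of Theorem \ref{local}}\label{plocal}
After multiplying all weights by $\rho^2$ we may assume that $\rho=1$. The last inequality in \eqref{sandwich} is \eqref{Lambda}. Both $\frac12Y_+^2$ and $\Lambda(Y)$ are nondecreasing functions of $Y$. So by the quantile coupling it suffices to prove that
\begin{equation}\label{twodom}
\tfrac12Y_+^2\preceq L_o(\ttau)\preceq\Lambda(Y).
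\end{equation}
We obtain both bounds from one martingale, run with two different clocks.

Let $\phi=\eta-\eta_o$. For $U\subseteq V\setminus\{o\}$ and $a\in\mathbb{R}$ let $\mathcal{A}(U,a)$ be the event that $\phi\le a$ on $U$, and let $p(U,a)$ be its probability. By \eqref{lap},
$$\Cov(\Delta\phi(x),\phi_y)=1_{x=o}\qquad\text{for }x\notin U,\ y\in U.$$
Apply \eqref{tilt} with $A=\Delta\phi(x)$ and with $f$ the indicator of $\mathcal{A}(U,a)$. The case $x=o$ shows that $p$ is smooth in $a$. Differentiating at $t=0$ gives
\begin{equation}\label{ward}
\E\big(\Delta\phi(x)1_{\mathcal{A}(U,a)}\big)=-1_{x=o}\,\partial_ap(U,a)\qquad\text{for }x\notin U.
\end{equation}

Let $K$ be a smooth function with $K'>0$ on an interval $[a_1,a_0]$. Define a decreasing level $a(t)$ by
$$K(a(t))=K(a_0)-L_o(t),$$
up to the time $\zeta$ at which it reaches $a_1$. The level moves only while the walk is at $o$, and then its derivative is $-1/(d_oK'(a))$. Almost surely $X_\zeta=o$. Put
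$$\Psi(U,x,a)=\E\brac{\brac{1-\frac{\phi_x}{K'(a)}}1_{\mathcal{A}(U,a)}}.$$
Then $\Psi(U,o,a)=p(U,a)$ and $\Psi(\emptyset,x,a)=1$.

For fixed $U$, the process $\Psi(U,X_t,a(t))$ is a bounded martingale up to time $\min\{T_U,\zeta\}$. Indeed, at $x\notin U\cup\{o\}$ the level is frozen and $\Delta\Psi=0$ by \eqref{ward}. At $o$, the jumps of the walk contribute a drift of $\partial_ap/(d_oK')$ by \eqref{ward}, and the motion of the level contributes $-\partial_ap/(d_oK')$.

Now let $U(t)$ be the set of vertices not visited by time $t$, and let $\Psi_t=\Psi(U(t),X_t,a(t))$, stopped at $\theta=\min\{\ttau,\zeta\}$. This process is a martingale, apart from an extra jump each time a vertex $x$ is removed from the current set $U$. The extra jump is
\begin{equation}\label{jump}
\Psi(U\setminus\{x\},x,a)-\Psi(U,x,a)=\E\brac{\brac{1-\frac{\phi_x}{K'(a)}}1_{\{\phi_x>a\}}1_{\mathcal{A}(U\setminus\{x\},a)}}.
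\end{equation}
The initial and final values are
\begin{equation}\label{values}
\Psi_0=\Pr(Y\le a_0),\qquad
\Psi_\theta=\begin{cases}1&\text{if }L_o(\ttau)<K(a_0)-K(a_1),\\ p(U(\zeta),a_1)&\text{otherwise,}\end{cases}
\end{equation}
and $U(\zeta)\ne\emptyset$ in the second case.

\subsection{Lower Bound}
Take $K(a)=a^2/2$ and $0<a_1<a_0$. Then $K'(a)=a$, so \eqref{jump} is nonpositive and $\E\Psi_\theta\le\Psi_0$. Letting $a_1\to0$ in \eqref{values}, we get $\Pr(L_o(\ttau)<a_0^2/2)\le\Pr(Y\le a_0)$ for all $a_0>0$. This gives the first half of \eqref{twodom}.

\subsection{Upper Bound}
Take $K=\Lambda$, so that $K'=\kappa$. We claim that \eqref{jump} is now nonnegative. We can write $\phi_y=\lambda_y\phi_x+\phi'_y$, where $\phi'$ is independent of $\phi_x$ and $\lambda_y=\Cov(\phi_x,\phi_y)/\Var(\phi_x)\ge0$. So
$$q(s)=\Pr\big(\mathcal{A}(U\setminus\{x\},a)\mid\phi_x=s\big)$$
is nonincreasing in $s$. An increasing and a nonincreasing function of one random variable have nonpositive covariance. Since $\Var(\phi_x)\le1$, we get from \eqref{smallvar} that
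\begin{align*}
\E(\phi_xq(\phi_x)\mid\phi_x>a)&\le\E(\phi_x\mid\phi_x>a)\,\E(q(\phi_x)\mid\phi_x>a)\\
&\le\kappa(a)\,\E(q(\phi_x)\mid\phi_x>a).
\end{align*}
This proves the claim. Hence $\Psi_0\le\E\Psi_\theta$, and \eqref{values} gives
$$\Pr(Y\le a_0)\le\Pr\big(L_o(\ttau)\le\Lambda(a_0)\big)+\max_{x\ne o}\Pr(\phi_x\le a_1).$$
Letting $a_1\to-\infty$ gives the second half of \eqref{twodom}. \qed

\begin{Remark}
Theorem \ref{local} extends to arbitrary thresholds for the local times. Given $b_x\ge0$ for $x\ne o$, let $\ttau_b$ be the infimum of the times at which $L_x>b_x^2/2$ for all $x\ne o$. Then \eqref{sandwich} holds for $L_o(\ttau_b)$ with $Y=\max_{x\ne o}(\eta_x-\eta_o+b_x)$.

To see this, attach $k$ leaves to each $x$ with $b_x>0$, by edges of weight $2b_x^{-2}\log k$. This does not change the law of the pinned field on $V$, or of the local times on $V$ as a function of $L_o$. Each leaf at $x$ is first visited when $L_x$ reaches an independent exponential variable of mean $b_x^2/(2\log k)$. As $k\to\infty$, the largest of these variables tends to $b_x^2/2$ in probability. Likewise the largest increment of the field from $x$ to one of its leaves tends to $b_x$, and the largest resistance from $o$ tends to $\rho^2$. Almost surely no $L_x$ with $b_x>0$ equals $b_x^2/2$ while the walk is at $o$. So the value of $L_o$ when the enlarged graph is covered tends in law to $L_o(\ttau_b)$, and the two dominations pass to the limit.
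\end{Remark}

\section{Proofs of Corollaries \ref{window} and \ref{airy}}\label{pcor}
\begin{proof}[Proof of Corollary \ref{window}]
Write $(\eta^*)^2=M^2+2M(\eta^*-M)+(\eta^*-M)^2$. Theorems \ref{mean} and \ref{law} and \eqref{var} give
$$\E\big|\tau-C_G-2|E|M(\eta^*-M)\big|=O\big(H\log(2C_G/H)\big)=o\big(\sqrt{HC_G}\big).$$
It remains to note that $2|E|M\s=\sqrt{2H|E|M^2}=(1+o(1))\sqrt{2HC_G}$ and that $\E|\eta^*-M|\le\s$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{airy}]
Write the vertices as $(i,z)$ with $i\in\mathbb{Z}_k$ and $z\in V(F_k)$. The Laplacian preserves the space of functions of $i$ alone, and also its orthogonal complement. Accordingly
$$\eta_{(i,z)}=\beta_i+\chi_{(i,z)}.$$
The vector $\beta$ has sum zero and density proportional to $\exp(-\frac k2\sum_i(\beta_{i+1}-\beta_i)^2)$. So we can take $\beta_i=B(i/k)-\frac1k\sum_jB(j/k)$, where $B$ is a standard Brownian bridge.

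The covariance matrix $\Gamma$ of $\chi$ is the inverse of $-\Delta$ on the orthogonal complement. Since the $F_k$ are expanders of fixed degree, its $n-k$ nonzero eigenvalues are all $\Theta(1)$. By transitivity, $\Gamma_{xx}=g$ does not depend on $x$. It follows that $g=\Theta(1)$ and $\sum_y\Gamma_{xy}^2=O(1)$. In particular $Z_{xx}=O(1)$, and so $H=O(n)$ by \eqref{hit}.

Put $m=\sqrt{2g\log n}$. We claim that if $A\subseteq V$ is a deterministic set of size $\Omega(n)$, then
\begin{equation}\label{flat}
\max_{x\in A}\chi_x-m\to0\quad\text{in probability.}
\end{equation}
The union bound gives $\Pr(\max_x\chi_x>m)\to0$. For the other direction let $\delta=\log^{-2}n$. For each $x$ there are $O(\log^4n)$ vertices $y$ with $\Gamma_{xy}>\delta g$. So we can greedily choose $A'\subseteq A$, of size at least $n/\log^5n$, in which all pairwise covariances are at most $\delta g$. By Slepian's lemma (see \cite{Chat}), $\max_{A'}\chi$ stochastically dominates
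$$\sqrt{g(1-\delta)}\,\max_{x\in A'}\xi_x+\sqrt{g\delta}\,\xi,$$
where $\xi$ and the $\xi_x$ are independent standard normals. This variable is $m-o(1)$ in probability, which proves \eqref{flat}.

Now split the cycle into a fixed number $r$ of nearly equal arcs, and apply \eqref{flat} to the vertices over each arc. We find that $|\eta^*-m-\max_i\beta_i|$ is at most the largest oscillation of $B$ on an arc, plus a term that tends to zero in probability. Letting $r\to\infty$ shows that
$$\eta^*-m\ \longrightarrow\ \max B-\int_0^1B(t)\,dt\quad\text{in distribution.}$$
By symmetry the limit has the law of $\int_0^1(B(t)-\min B)\,dt$. Vervaat \cite{Ver} showed that a Brownian bridge, shifted cyclically to start at its minimum, is a standard Brownian excursion. So the limit is the area under such an excursion.

Since $m\to\infty$, the variable $((\eta^*)^2-m^2)/2m$ has the same limit. By Theorem \ref{law} and the first item of Theorem \ref{known}, we can couple $\tau$ with $|E|(\eta^*)^2$ with an expected error of $O(n\log\log n)=o(|E|m)$. The corollary follows.
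\end{proof}

\end{document}
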